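\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lone}{{\ell^1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Bounded negative curvature and simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete manifold of finite volume and sectional curvature
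$-1\leq K<0$ has positive simplicial volume in dimensions four and five. We also
construct such a $4$-manifold whose compactification has zero relative simplicial
volume. The main tool is a decomposition of the thin part along amenable subgroups.
\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be an oriented connected complete Riemannian $n$-manifold of finite volume.
Its \emph{simplicial volume} $\|M\|$ is the infimum of the $\ell^1$-norms of the
locally finite real fundamental cycles. By a theorem of Gromov and Thurston
\cite{Gro82}, $\|M\|$ is positive if the sectional curvature $K$ is pinched between
two negative constants. For open manifolds the condition $-1\leq K<0$ is much weaker
than pinching. The manifold need not be tame, and its ends may carry non-amenable
groups: for instance, the cross section of an end may be a non-trivial graph manifold
\cite{AS92}. See \cite{Bel16} for a survey.

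Does the Gromov--Thurston theorem survive under this weaker condition? Positivity is
known for complements of suitable totally geodesic subsets of hyperbolic manifolds,
where it comes from relative hyperbolicity \cite{Bel12,BHr13}. On the other hand,
locally symmetric spaces of rational rank at least three have zero simplicial volume
\cite{LS09}, although they have finite volume, bounded non-positive curvature and
negative Ricci curvature. As far as we know, the question was open in every dimension
$n\geq4$. We answer it in dimensions four and five.

For $x\in M$, let $a(x)$ be the minimum of $-K$ over the closed ball of radius one
around $x$.

\begin{introthm}\label{thm:positive}
Let $3\leq n\leq5$ and let $M$ be an oriented connected complete Riemannian
$n$-manifold of finite volume with $-1\leq K<0$. Then
\[
 \|M\|\geq c_n\int_M a(x)^n\,d\vol>0,
\]
where $c_n>0$ depends only on $n$.
\end{introthm}

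No tameness, analyticity or visibility assumption is made. If $M$ is the interior of
a compact manifold $\overline M$, then $\|M\|\geq\|\overline M,\partial\overline M\|$,
and positivity is usually proved by bounding the relative simplicial volume from
below. For this invariant our question has a negative answer.

\begin{introthm}\label{thm:relative}
There is a compact oriented connected $4$-manifold $\overline V$ whose interior $V$
admits a complete metric of finite volume with $-1\leq K<0$, and such that
\[
 0=\|\overline V,\partial\overline V\|<\|V\|<\infty .
\]
\end{introthm}

\begin{rem}\label{rem:earlier}
The bounded cocycle behind Theorem~\ref{thm:positive} comes from the barycentre method
\cite{BCG95,LaS06}, in the localized form that Connell and Wang developed for closed
manifolds \cite{CW19,CW20}. On an open manifold this only controls fundamental cycles
with simplices of bounded diameter, because straightening an arbitrary cycle destroys
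local finiteness. Removing this restriction is the main point of the paper. Our
analysis of the thin part adapts the half-dimensional collapse of ends due to Avramidi
and Nguyen Phan \cite{ANP19}. Section~\ref{sec:trees} combines the aligned chains of
Bucher and Monod \cite{BM19} with the treatment of amenable edge groups in
\cite{BBF14}. Theorem~\ref{thm:relative} relies on the metrics of Abresch and
Schroeder \cite{AS92}, who already used the $120$-cell to produce examples, and on a
recent theorem of Monod and Zhou \cite{MZ26}.
\end{rem}

Let $M$ be as in Theorem~\ref{thm:positive}. By Gromov's main inequality \cite{Gro82},
there is a constant $C_M$ such that $|\deg f|\leq C_M\vol(N)$ for every proper
continuous map $f\colon N\to M$ from an oriented connected complete $n$-manifold with
$\Ric\geq-(n-1)$. The map need not be Lipschitz. In particular, $M$ has positive
minimal volume, the infimum being taken over all complete metrics with $|K|\leq1$.

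\begin{rem}\label{rem:range}
We do not settle the positivity of $\|M\|$ for $n\geq6$. The bound on the dimension is
used only in Proposition~\ref{prop:graph}.
\end{rem}

\section{Preliminaries}
In this section and in Section~\ref{sec:proof1}, $M$ is as in
Theorem~\ref{thm:positive}, $X$ is its universal cover and $\Gamma=\pi_1(M)$.
Chains have real coefficients.

\subsection{Amenable actions and \texorpdfstring{$\ell^1$}{l1}-homology}
\label{sub:l1}
Let a group $G$ act on a non-empty set $E$. We denote by $C_\bullet(E)$ the complex of
oriented simplicial chains of the full simplex on $E$, with the $\ell^1$-norm; tuples
with a repeated entry are zero. Let $C^\lone_\bullet(E)_G$ be the quotient of its
completion by the closed span of the chains $gy-y$. The \emph{$\ell^1$-homology}
$H^\lone_\bullet(G)$ is the homology of $C^\lone_\bullet(G)_G$, with the quotient
seminorm.

If the stabilizers of the action on $E$ are amenable, then every $G$-map $G\to E$
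induces an isomorphism
\begin{equation}\label{eq:amenable}
 H^\lone_\bullet(G)\cong H_\bullet\bigl(C^\lone_\bullet(E)_G\bigr).
\end{equation}
Indeed, the dual map is an isomorphism in cohomology, because bounded alternating
invariant functions on $E$ compute the bounded cohomology of $G$
\cite[Chapter~4]{Fri17}. Moreover, a morphism of Banach chain complexes is an
isomorphism in homology if its dual is an isomorphism in cohomology
\cite[Theorem~1.1]{Loh08}. By the usual prism homotopy, \eqref{eq:amenable} does not
depend on the $G$-map and is natural for equivariant maps. Taking for $E$ a point shows
that amenable groups have no $\ell^1$-homology in positive degrees.

Bounded cohomology classes can be evaluated on $\ell^1$-homology. We say that
$\alpha\in H^k_b(G;\R)$ is \emph{weakly trivial} if it vanishes on $H^\lone_k(G)$.
This property is preserved by pullback along homomorphisms.

\subsection{Barycentric simplices}\label{sub:bary}
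For $p\in X$, the function $f_p=\sqrt{1+d(p,\cdot)^2}$ is smooth and proper, and its
Hessian is positive definite. Given $p_0,\dots,p_k\in X$, let $[p_0,\dots,p_k]$ be the
singular simplex that sends $t\in\Delta^k$ to the minimum point of $\sum t_if_{p_i}$.
It is smooth, and the construction is compatible with faces, permutations and
isometries. Since projections onto convex sets do not increase distances, the simplex
lies in every closed ball containing its vertices.

Fix a smooth compactly supported function $\varphi$ on $M$ with $0\leq\varphi\leq a^n$.
Let $\omega=\varphi\,d\vol$, and define
\[
 c(p_0,\dots,p_n)=\int_{[p_0,\dots,p_n]}\widetilde\omega .
\]
By Stokes' theorem, $c$ is an alternating $\Gamma$-invariant cocycle on the set $X$.

\begin{lemma}\label{lem:bounded}
There is a constant $C_n$, depending only on $n$, such that $|c|\leq C_n$.
\end{lemma}
\begin{proof}
Let $x\in X$ and let $a\in(0,1]$ be the value of the function $a$ at the image of $x$.
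Write $\nabla f_p(x)=\tau v$ with $|v|=1$ and $0\leq\tau\leq1$. We claim that
\begin{equation}\label{eq:hess}
 \nabla^2f_p(x)\geq\tfrac a2\,(I-v\otimes v).
\end{equation}
The Hessian preserves $v^\perp$, so it suffices to bound it there. If $d(p,x)\leq1$,
comparison with Euclidean space gives the lower bound $1/\sqrt2$. Otherwise
$\tau\geq1/\sqrt2$, and Riccati comparison on the last unit segment of the geodesic
from $p$ to $x$ gives the lower bound $\tau\sqrt a\tanh\sqrt a\geq a/2$.

Endow the interior of $\Delta^n$ with the metric $\sum dt_i^2/t_i$, which has finite
volume. Let $\sigma=[p_0,\dots,p_n]$. At the point $x=\sigma(t)$, set
$P=\sum t_i\nabla^2f_{p_i}$ and $Q=\sum t_i\,v_i\otimes v_i$. Differentiating the
equation $\sum t_i\nabla f_{p_i}=0$, we get $P\,d\sigma(u)=-\sum u_i\tau_iv_i$. By the
Cauchy--Schwarz inequality,
\[
 \det P\cdot|\Jac\sigma|\leq\sqrt{\det Q}.
\]
The eigenvalues $\mu_1\geq\dots\geq\mu_n\geq0$ of $Q$ have sum one. Thus
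$1-\mu_1\geq\mu_2$, and $1-\mu_i\geq1/2$ for $i\geq2$. As $n\geq3$, we obtain
\[
 \sqrt{\det Q}\leq\mu_2\leq2^{n-1}\det(I-Q)\leq2^{2n-1}a^{-n}\det P,
\]
where the last step is \eqref{eq:hess}. Hence $a^n|\Jac\sigma|\leq2^{2n-1}$, and we
integrate over $\Delta^n$.
\end{proof}

We write $[c]\in H^n_b(\Gamma;\R)$ for the class of $c$. We also regard $c$ as a bounded
singular cocycle on $M$, by evaluating it on the vertices of a lift of each simplex.

\subsection{Parabolic subgroups}
For the facts on boundaries used here, see \cite{BGS85,BH99}. Set
$d_\gamma(x)=d(x,\gamma x)$. A non-trivial $\gamma\in\Gamma$ is \emph{axial} if
$d_\gamma$ has a minimum, and \emph{parabolic} otherwise. Since $X$ contains no flat
strips, an axial element has a unique axis, and the stabilizer of this axis is infinite
cyclic. It follows that a non-trivial abelian subgroup of $\Gamma$ is either generated
by an axial element, or all of its non-trivial elements are parabolic.

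\begin{lemma}\label{lem:vertex}
If $\xi\in\partial X$ is fixed by a parabolic element, then the restriction of $[c]$ to
the stabilizer $\Gamma_\xi$ is weakly trivial.
\end{lemma}
\begin{proof}
Let $\gamma\in\Gamma_\xi$ be parabolic and let $r$ be a ray to $\xi$. We first show that
the image of $r(t)$ in $M$ leaves every compact set. Otherwise there are
$t_j\to\infty$ and $\gamma_j\in\Gamma$ such that the geodesics
$\gamma_jr(t_j+\cdot)$ converge to a line $L$. The function $d_\gamma\circ r$ is
non-increasing. By discreteness, we may therefore assume that
$\gamma_j\gamma\gamma_j^{-1}$ is a fixed element $\gamma'$, and $d_{\gamma'}$ is then
constant on $L$. By the Flat Strip Theorem, $\gamma'L=L$. So $\gamma'$ is axial, a
contradiction.

The cocycles $c_t(g_0,\dots,g_n)=c(g_0r(t),\dots,g_nr(t))$ on $\Gamma_\xi$ are uniformly
bounded, and each of them represents the restriction of $[c]$. For fixed
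$g_0,\dots,g_n$, the simplex $[g_0r(t),\dots,g_nr(t)]$ stays at bounded distance from
$r(t)$, so it misses the support of $\widetilde\omega$ for large $t$. Thus $c_t\to0$
pointwise, and we conclude by dominated convergence.
\end{proof}

Let $\cP$ be the set of commensurability classes of non-trivial finitely generated
abelian subgroups of $\Gamma$. We write $A\leq B$ if a representative of $A$ is
contained in a representative of $B$. Then $A<B$ implies $\rk A<\rk B$. Each class is
axial or parabolic, and an axial class is comparable with no other class. The group
$\Gamma$ acts on $\cP$ by conjugation.

The angular metric $\angle=\sup_x\angle_x$ on $\partial X$ is complete, CAT(1), and
lower semicontinuous for the cone topology. We shall use that $(\partial X,\angle)$ is
finite-dimensional, and that a complete finite-dimensional CAT(1) space of diameter at
most $\pi/2$ has a unique circumcentre \cite[Section~1]{FNS06}. Let $b_\xi$ denote the
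Busemann function of $\xi$, normalized at a fixed base point. The following lemma is a
variant of a construction in \cite{ANP19}.

\begin{lemma}\label{lem:centres}
There is an equivariant map $A\mapsto\xi(A)$ from the parabolic classes to $\partial X$
with the following property. If $A\leq B$, then $\angle(\xi(A),\xi(B))\leq\pi/2$, and
every representative of $B$ preserves $b_{\xi(A)}$.
\end{lemma}
\begin{proof}
Let $A_0$ represent $A$, and let $\Fix(A_0)$ be its fixed set in $\partial X$. Pick
$1\neq\gamma\in A_0$. The sets $\{d_\gamma\leq\inf d_\gamma+1/i\}$ are closed, convex
and $A_0$-invariant, and their intersection is empty. Let $p_i$ be the projections onto
them. As these are $1$-Lipschitz and $A_0$-equivariant, along a subsequence $p_i(x)$
converges to a point $\zeta\in\Fix(A_0)$ that does not depend on $x$. If
$\eta\in\Fix(A_0)$, the ray from $p_i(x)$ to $\eta$ stays in the $i$-th set. It
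therefore makes an angle of at least $\pi/2$ with the segment to $x$, so that
$\angle_x(p_i(x),\eta)\leq\pi/2$. Hence $\angle(\zeta,\eta)\leq\pi/2$.

Let $\Phi$ be the closure, in the cone topology, of the union of the fixed sets of all
representatives of $A$. Apply the previous paragraph to the subgroups of $j!$-th powers
in $A_0$, and take an accumulation point. By lower semicontinuity, the set
\[
 Z=\{\zeta\in\Phi:\angle(\zeta,\eta)\leq\pi/2\text{ for all }\eta\in\Phi\}
\]
is non-empty. Closed balls of radius $\pi/2$ are convex, so the closed convex hull of
$Z$ has diameter at most $\pi/2$ and lies within $\pi/2$ of each point of $\Phi$. Let
$\xi(A)$ be its circumcentre. This definition is equivariant.

Now let $B_0$ represent $B\geq A$. It contains a representative $A_0$ of $A$, and by
equivariance it fixes $\xi(A)$ and $\xi(B)$. In particular $\xi(B)\in\Phi$, which gives
the bound on the angle. Suppose that $b_{\xi(A)}\circ h=b_{\xi(A)}+\chi$ for some
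$h\in B_0$ and $\chi>0$. Then $\ell=\lim d(x,h^jx)/j$ is positive, so by
\cite[Theorem~2.1]{KM99} there is a ray $r$ with $d(h^jx,r(j\ell))=o(j)$. Since $h$
commutes with $A_0$, the point $r(\infty)=\lim h^jx$ lies in $\Fix(A_0)\subseteq\Phi$.
Thus $b_{\xi(A)}$ is non-increasing along $r$. This gives $j\chi\leq o(j)$, which is
absurd.
\end{proof}

\begin{lemma}\label{lem:horospheres}
If $\xi\neq\eta$ and $\angle(\xi,\eta)\leq\pi/2$, then $Y=\{b_\xi=b_\eta=0\}$ is a
contractible manifold of dimension $n-2$.
\end{lemma}
\begin{proof}
Busemann functions are of class $C^2$, and our two gradients are everywhere linearly
independent. Let $f=b_\xi-b_\eta$. Along a ray to $\xi$ the function $f$ is concave with
negative derivative, so it tends to $-\infty$. Flowing towards $\xi$ therefore
deformation retracts $\{f\geq0\}$ onto $\{f=0\}$. In the same way, flowing towards
$\eta$ deformation retracts $X$ onto $\{f\geq0\}$. Hence $\{f=0\}$ is contractible. The
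vector field
\[
 \frac{\nabla b_\xi+\nabla b_\eta}{1+\langle\nabla b_\xi,\nabla b_\eta\rangle}
\]
is bounded, and both Busemann functions have derivative one along it. Its flow
identifies $\{f=0\}$ with $Y\times\R$.
\end{proof}

\subsection{Groups acting in dimension three}
If $\Z^k$ acts freely and properly on a contractible $m$-manifold $Y$, then $k\leq m$.
If $k=m$, the quotient has non-zero top homology and is compact. In that case $\Z^k$ has
finite index in every larger group acting freely and properly on $Y$.

\begin{lemma}\label{lem:three}
Let $G$ act freely and properly on a contractible manifold of dimension at most three.
If $G$ has a commensurated subgroup $B\cong\Z^2$, then $G$ is amenable.
\end{lemma}
\begin{proof}
By the above, we may assume that the dimension is three. Amenability is preserved by
directed unions and finite extensions, so we may also assume that $G$ is finitely
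generated and preserves the orientation. By Scott's Core Theorem \cite{Sco73} and
geometrization, $G$ is the fundamental group of a compact $3$-manifold that is Haken or
Seifert fibred. Hence its abelian subgroups are separable \cite{Ham01,Sco78}.

We argue as in \cite{CKRW20}. Let $s$ range over a finite symmetric generating set.
Since $sBs^{-1}$ is separable and meets $B$ in a subgroup of finite index, there is a
finite index subgroup $G_s\leq G$ with $G_s\cap B\subseteq sBs^{-1}$. Let $N$ be the
normal core of $\bigcap G_s$. Then $s^{-1}(N\cap B)s\subseteq N\cap B$ for every $s$, so
$N\cap B\cong\Z^2$ is normal in $G$. The quotient of a compact $3$-manifold group by a
finitely generated infinite non-cyclic normal subgroup is finite or two-ended
\cite[Theorem~11.1]{Hem76}. So $G$ is virtually polycyclic.
\end{proof}

\section{From vertex groups to groups acting on trees}\label{sec:trees}

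\begin{prop}\label{prop:tree}
Let a group $H$ act on a tree $T$ without inversions and with amenable edge stabilizers.
Let $k\geq3$ and $\alpha\in H^k_b(H;\R)$. If the restriction of $\alpha$ to every vertex
stabilizer is weakly trivial, then $\alpha$ is weakly trivial.
\end{prop}

One cannot replace ``weakly trivial'' by ``trivial'' here, since non-abelian free groups
have non-zero bounded cohomology in every degree $k\geq2$ \cite{MZ26}.

\subsection{Stars and aligned simplices}
We may assume that the set $E$ of edges of $T$ is non-empty. The \emph{hull} of a finite
set $F\subseteq E$ is the smallest subtree containing it. We call $F$ \emph{aligned} if
its hull is a segment, and a \emph{star} if its elements share a vertex. Let $D$ be the
simplicial complex with vertex set $E$ whose simplices are the aligned sets and the
stars. A simplex of dimension at least two belongs to only one of the two types.

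We call $F$ \emph{saturated} if it contains every edge of its hull that is incident to a
vertex of degree at least three in the hull.

\begin{lemma}\label{lem:saturated}
If $F$ is non-empty and saturated, the subcomplex $D[F]$ spanned by $F$ is contractible.
\end{lemma}
\begin{proof}
We argue by induction and assume $|F|\geq2$. Let $e\in F$ contain a leaf of the hull, and
let $v$ be its other endpoint. The set $F\setminus\{e\}$ is saturated, so it is enough to
show that the link of $e$ in $D[F]$ is contractible.

Let $T_1,\dots,T_r$ be the other branches of the hull at $v$. By saturation, there is an
edge $e_i\in F$ that lies on every segment from $e$ to an element of $F$ in $T_i$. The
aligned simplices containing $e$ thus contribute $r$ disjoint cones to the link, with
apices $e_1,\dots,e_r$. If $r=1$, this is the whole link. If $r\geq2$, all the $e_i$ are
incident to $v$, and the stars contribute exactly the simplex $\{e_1,\dots,e_r\}$ and its
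faces. In both cases the link is contractible.
\end{proof}

\begin{lemma}\label{lem:retract}
There is an equivariant chain map $\pi\colon C_\bullet(E)\to C_\bullet(E)$, with image in
the chains of $D$, that is equivariantly chain homotopic to the identity. Both $\pi$ and
the homotopy are bounded in each degree.
\end{lemma}
\begin{proof}
For a finite set $\sigma\subseteq E$, let $\widehat\sigma$ be the saturated set obtained
by adding the required edges of its hull. We have $|\widehat\sigma|\leq4|\sigma|$, and
$\tau\subseteq\sigma$ implies $\widehat\tau\subseteq\widehat\sigma$. Let $\pi$ be the
identity in degree zero. Inductively, let $\pi(\sigma)$ be the chain of least Euclidean
norm in $D[\widehat\sigma]$ with boundary $\pi(\partial\sigma)$. It exists by
Lemma~\ref{lem:saturated}, and its uniqueness gives equivariance. In each degree only
finitely many isomorphism types of complexes $D[\widehat\sigma]$ occur, so $\pi$ is
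bounded. The homotopy is constructed in the same way, inside the full simplex on
$\widehat\sigma$.
\end{proof}

\begin{lemma}\label{lem:aligned}
Let $k\geq3$. Every cycle $y\in C^\lone_k(E)_H$ supported on aligned simplices is a limit
of boundaries.
\end{lemma}
\begin{proof}
Let $\sigma$ be an aligned simplex of dimension $j\geq1$. Number the edges of its hull by
consecutive integers, so that $\pm\sigma=(x_0,\dots,x_j)$ with $x_0<\dots<x_j$. We call
$x_j-x_0$ the \emph{length} of $\sigma$. Fix $m\geq1$, let $\rho_s$ be the nearest point
projection of $\Z$ onto $\{s,\dots,s+m\}$, and set
\[
 Q_m(x_0,\dots,x_j)=\frac1m\sum_{s\in\Z}\bigl(\rho_s(x_0),\dots,\rho_s(x_j)\bigr).
\]
Only finitely many terms are non-zero. Their entries lie in $[x_0,x_j]$, so they are
aligned simplices of length at most $m$. The sum is unchanged if the numbering is
translated or reflected. Hence $Q_m$ is well defined and equivariant, and
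$\partial Q_m=Q_m\partial$ on simplices of dimension at least two.

If $j\geq2$, a non-zero term must satisfy $s<x_1<s+m$. Thus $\|Q_m\|\leq1$ in these
degrees. If moreover $\sigma$ has length $\ell\leq m$, then $m-\ell+1$ of the terms equal
$(x_0,\dots,x_j)$, so $\|Q_m\sigma-\sigma\|\leq2\ell/m$. As $k-1\geq2$, it follows that
$Q_my$ is a cycle and that $Q_my\to y$.

It remains to show that an aligned cycle $y'$ of degree $k$, supported on simplices of
length at most $m$, is a boundary. Let $x*\sigma$ denote the cone on $\sigma$ with apex
$x$, and set
\[
 g(\sigma)=\tfrac12\bigl((x_0+1)*\sigma+(x_j-1)*\sigma\bigr).
\]
This operator is equivariant and has norm at most one. Using
$\partial(x*\sigma)=\sigma-x*\partial\sigma$, we find that for $j\geq2$ the chain
$\sigma-\partial g\sigma-g\partial\sigma$ is a combination of the four simplices
\begin{gather*}
 (x_0+1)*(x_1,\dots,x_j),\qquad(x_1+1)*(x_1,\dots,x_j),\\
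 (x_j-1)*(x_0,\dots,x_{j-1}),\qquad(x_{j-1}-1)*(x_0,\dots,x_{j-1}).
\end{gather*}
Each of them is zero or shorter than $\sigma$. Therefore $y'-\partial gy'$ is an aligned
cycle supported on simplices of length at most $m-1$. After $m$ such steps we reach zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tree}}
Since edge stabilizers are amenable, we can represent $\alpha$ by a bounded alternating
invariant cocycle $f$ on $E$. We have to show that $f(y)=0$ for every cycle
$y\in C^\lone_k(E)_H$. By Lemma~\ref{lem:retract}, we may assume that $y$ is supported on
$D$.

Let $E_v$ be the set of edges at a vertex $v$. We decompose $y$ as an absolutely
convergent sum
\[
 y=y_{\mathrm{al}}+\sum_v y_v,\qquad y_v\in C^\lone_k(E_v)_{H_v},
\]
where $y_{\mathrm{al}}$ is aligned and $v$ runs over representatives of the orbits of
vertices. The same direct sum decomposition holds in degree $k-1\geq2$, and the boundary
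respects it. So every summand is a cycle. We have $f(y_{\mathrm{al}})=0$ by
Lemma~\ref{lem:aligned}. The group $H_v$ acts on $E_v$ with amenable stabilizers, so
$f(y_v)=0$ by \eqref{eq:amenable} and the hypothesis. \qed

\section{Proof of Theorem~\ref{thm:positive}}\label{sec:proof1}
By the Margulis Lemma \cite{BGS85}, there is $\varepsilon>0$ such that, for every
$x\in X$, the elements with $d_\gamma(x)<\varepsilon$ generate a virtually nilpotent
group. Let
\[
 \widetilde U=\bigcup_{\gamma\neq1}\{d_\gamma<\varepsilon\},\qquad
 U=\widetilde U/\Gamma .
\]
Since $M$ has finite volume, $M\setminus U$ is compact.

\begin{lemma}\label{lem:poset}
There is a continuous equivariant map from $\widetilde U$ to the order complex $|\cP|$.
\end{lemma}
\begin{proof}
The sets $\{d_\gamma<\varepsilon\}$ form a locally finite cover of $\widetilde U$.
Normalizing the functions $\max(\varepsilon-d_\gamma,0)$, we get an equivariant map to
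its nerve. A simplex of the nerve is a finite set $S\subseteq\Gamma$ that generates an
infinite virtually nilpotent group.

Given a chain of simplices $S_0\subset\dots\subset S_j$, choose a nilpotent subgroup $N$
of finite index in $\langle S_j\rangle$. The groups $N\cap\langle S_i\rangle$ are nested,
so their centres commute and generate a non-trivial finitely generated abelian group. In
a torsion-free nilpotent group, the centre of a finite index subgroup is its intersection
with the centre. Hence the class of this abelian group does not depend on $N$, and it can
only increase when the chain is enlarged. This defines an equivariant simplicial map from
the second barycentric subdivision of the nerve to $|\cP|$.
\end{proof}

\begin{prop}\label{prop:graph}
There are a graph $\cG$, on which $\Gamma$ acts without inversions, and a continuous
equivariant map $|\cP|\to\cG$, such that:
\begin{enumerate}
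\item the stabilizer of each vertex is cyclic or is the stabilizer of a parabolic fixed
point;
\item the stabilizer of each edge is amenable.
\end{enumerate}
\end{prop}
\begin{proof}
Call a pair of parabolic classes $A<B$ \emph{essential} if $\xi(A)\neq\xi(B)$. For such a
pair, let $G_{A,B}\leq\Gamma$ be the subgroup that preserves both $b_{\xi(A)}$ and
$b_{\xi(B)}$. By Lemmas~\ref{lem:centres} and~\ref{lem:horospheres}, it acts freely and
properly on a contractible manifold of dimension $n-2\leq3$, and it contains the
representatives of every class $C\geq B$. Consequently:
\begin{enumerate}
\item[$(*)$] every class $C\geq B$ has rank at most three. If $\rk C=3$, then its
representatives have finite index in $G_{A,B}$; in particular there is at most one such
$C$.
\end{enumerate}

The vertices of $\cG$ are the axial classes and the points $\xi(A)$, so (1) holds. There
are two kinds of oriented edges.
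\begin{enumerate}
\item[(a)] For each essential pair $A<B$ such that no class $C\geq B$ has rank three,
there is an edge from $\xi(A)$ to $\xi(B)$.
\item[(b)] For each class $C$ of rank three and each point $\xi\neq\xi(C)$ that equals
$\xi(A)$ for some $A<C$, there is one edge from $\xi$ to $\xi(C)$.
\end{enumerate}
For fixed $C$, the vertex $\xi(C)$ and the edges in (b) form a tree $\St(C)$.

The stabilizer of an edge fixes its two endpoints in $\partial X$ and shifts their
Busemann functions by constants. This gives a homomorphism to $\R^2$. In case (a) we have
$\rk B=2$, and the kernel is a subgroup of $G_{A,B}$ that contains and commensurates a
representative of $B$. It is amenable by Lemma~\ref{lem:three}. In case (b) the kernel
lies in $G_{A,C}$, which is virtually abelian by $(*)$. This proves (2).

We now define the map. It sends an axial class to itself and a parabolic class $A$ to
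$\xi(A)$. It is constant on each simplex whose vertices all have the same image. Let
$A<B$ be essential. If there is a class $C\geq B$ of rank three, it is unique by $(*)$,
and we send the edge $A<B$ to the geodesic from $\xi(A)$ to $\xi(B)$ in $\St(C)$.
Otherwise we send it to the corresponding edge of type (a).

Finally, let $A_0<\dots<A_j$ be a simplex with $j\geq2$ on whose vertices $\xi$ is not
constant. Some pair $A_i<A_j$ is essential, so $(*)$ forces $j=2$ and $\rk A_2=3$. The
boundary of this triangle has been mapped into the tree $\St(A_2)$, and we extend the map
by coning along geodesics to $\xi(A_2)$. This exhausts the simplices of $|\cP|$, and every
step is equivariant.
\end{proof}

\begin{lemma}\label{lem:thin}
The cocycle $c$ vanishes on every singular $\ell^1$-cycle of degree $n$ supported in $U$.
\end{lemma}
\begin{proof}
We may assume that the cycle lies in one component $U_0$ of $U$. Taking vertices of lifts
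to the universal cover of $U_0$ turns it into a class in $H^\lone_n(\pi_1(U_0))$. So it
suffices to show that the pullback of $[c]$ to $\pi_1(U_0)$ is weakly trivial.

By Lemma~\ref{lem:poset} and Proposition~\ref{prop:graph}, a component of the preimage of
$U_0$ in $X$ maps to a component $\cG_0$ of $\cG$. Let $T$ be the universal cover of
$\cG_0$. Let $H$ be the group of pairs $(\gamma,\widetilde\gamma)$, where
$\gamma\in\Gamma$ preserves $\cG_0$ and $\widetilde\gamma$ is a lift to $T$ of its action
on $\cG_0$. The projection $H\to\Gamma$ identifies the stabilizer of each vertex or edge
of $T$ with the stabilizer of its image in $\cG$. Thus edge stabilizers are amenable.
Moreover, $[c]$ is weakly trivial on vertex stabilizers: they are cyclic, or
Lemma~\ref{lem:vertex} applies. By Proposition~\ref{prop:tree}, the pullback of $[c]$ to
$H$ is weakly trivial.

Lifting the map to $\cG_0$ to universal covers, we see that $\pi_1(U_0)\to\Gamma$ factors
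through $H$. The lemma follows.
\end{proof}

A complete manifold of finite volume with $K\leq1$ and $\Ric\geq-(n-1)$ has finite
Lipschitz simplicial volume \cite{Gro82}, \cite[Section~1]{LS09}. Hence $M$ has a locally
finite fundamental cycle $z_0$ of finite $\ell^1$-norm whose simplices are uniformly
Lipschitz. Replace each of its simplices by the barycentric simplex on the vertices of a
lift. This moves points by a bounded amount, so the new cycle and the geodesic homotopy to
it are locally finite. The new cycle is therefore a smooth fundamental cycle, and
\[
 c(z_0)=\int_M\omega .
\]

Let now $z$ be any locally finite fundamental cycle of finite $\ell^1$-norm. We have
$z-z_0=\partial u$ for a locally finite chain $u$. Let $u_0$ be the part of $u$ formed by
the simplices that meet the compact set $M\setminus U$. It is a finite chain, so
\[
 z-z_0-\partial u_0=\partial(u-u_0)
\]
is an $\ell^1$-cycle supported in $U$. Lemma~\ref{lem:thin} gives $c(z)=c(z_0)$. By
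Lemma~\ref{lem:bounded},
\[
 \int_M\varphi\,d\vol=c(z)\leq C_n\|z\|_1 .
\]
Letting $\varphi$ increase to the positive continuous function $a^n$, we obtain the theorem
with $c_n=1/C_n$. \qed

\begin{rem}\label{rem:weak}
Lemma~\ref{lem:thin} does not say that $c$ has a bounded primitive near infinity. For the
manifold constructed in the next section, every non-zero bounded class remains non-zero
on every neighbourhood of infinity. This is why we work with weakly trivial classes.
\end{rem}

\section{Proof of Theorem~\ref{thm:relative}}
Let $P\subset\mathbb H^4$ be the compact right-angled $120$-cell. Its boundary is dual to
the $600$-cell: facets of $P$ correspond to vertices of the $600$-cell, and $2$-faces of
$P$ to edges. We call two edges of the $600$-cell \emph{opposite} if they are disjoint and
span a tetrahedron.

\subsection{A family of edges in the \texorpdfstring{$600$}{600}-cell}
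We recall the discrete Hopf fibration; see for example \cite{SR99}. The vertices of the
$600$-cell split into twelve decagons, the \emph{fibres}, indexed by the vertices of an
icosahedron. Over each face of the icosahedron lies a \emph{helix}: the thirty vertices of
its three fibres can be numbered $x_i$, $i\in\Z/30$, so that the fibres are the residue
classes modulo three and any four consecutive vertices span a tetrahedron. Each of the
$600$ tetrahedra arises in this way exactly once, and $x_i$ is adjacent to $x_j$ precisely
when $j-i\in\{\pm1,\pm2,\pm3\}$.

We call the edges $x_ix_{i+1}$ \emph{short} and the edges $x_ix_{i+2}$ \emph{long}. They
lie in three and in two tetrahedra of the helix, respectively. Every edge of the
$600$-cell lies in five tetrahedra. So an edge joining two different fibres is short in
one of the two helices that contain it, and long in the other.

\begin{lemma}\label{lem:edges}
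There is a set $\cE$ of edges of the $600$-cell such that:
\begin{enumerate}
\item no two edges of $\cE$ lie in a common triangle;
\item any two edges of $\cE$ are joined by a sequence in $\cE$ in which consecutive edges
are opposite;
\item every vertex lies in a tetrahedron that contains an edge of $\cE$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta,\Delta'$ be antipodal faces of the icosahedron. An \emph{apex} of a face is the
third vertex of an adjacent face. The six vertices outside $\Delta\cup\Delta'$ are the
three apices of $\Delta$ and the three apices of $\Delta'$. We make two observations.
\begin{itemize}
\item The long edges $x_ix_{i+2}$ and $x_{i+1}x_{i+3}$ are opposite. So the thirty long
edges of a helix form a cycle under this relation.
\item Each edge of the fibre over an apex of $\Delta$ is opposite to a short edge of the
adjacent helix, and this is a long edge over $\Delta$. Distinct fibre edges give distinct
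long edges. The same holds for $\Delta'$.
\end{itemize}

Choose a face $pqr$, where $p$ is an apex of $\Delta$, $q$ is a vertex of $\Delta'$ and
$r$ is an apex of $\Delta'$. Then $q$ is the only neighbour of $p$ in $\Delta'$, while $r$
has exactly one further neighbour $q'$ in $\Delta'$. Number the helix over $pqr$ so that
$y_0,y_1,y_2$ lie over $p,q,r$, respectively. Let $e^*$ be the long edge over $\Delta'$
that joins $y_1$ to the fibre over $q'$. We let $\cE$ consist of all long edges over
$\Delta$, all long edges over $\Delta'$ except $e^*$, and
\begin{equation}\label{eq:four}
 y_0y_3,\qquad y_1y_2,\qquad y_3y_4,\qquad y_2y_5 .
\end{equation}

For (1), we check that whenever two edges of $\cE$ share a vertex, their other endpoints
are not adjacent. For two long edges of one helix, and for two edges in \eqref{eq:four},
the indices of these endpoints differ by four. The remaining pairs meet at $y_1$ or at
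$y_4$. The only long edge of $\cE$ at $y_1$ ends over the vertex of $\Delta'$ that is not
adjacent to $r$, so its endpoint is not adjacent to $y_2$. The long edges at $y_4$ end over
vertices not adjacent to $p$, so their endpoints are not adjacent to $y_3$.

Consecutive edges in \eqref{eq:four} are opposite. The fibre edge $y_0y_3$ is opposite to a
long edge over $\Delta$. The fibre edge $y_2y_5$ is opposite to a long edge over $\Delta'$,
which is not $e^*$ because $y_1$ and $y_5$ are not adjacent. Together with the first
observation, this gives (2).

Every vertex over $\Delta\cup\Delta'$ lies on two long edges of its helix. Every other
vertex lies on two fibre edges, which are opposite to two distinct long edges over $\Delta$
or $\Delta'$. As only one long edge was omitted, (3) holds.
\end{proof}

\subsection{The manifold}
Let $N$ be the closed oriented hyperbolic $4$-manifold obtained from copies of $P$ indexed
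by $(\Z/2)^{120}$, where two copies are glued along their $i$-th facet if their indices
differ exactly in the $i$-th coordinate. Let $R\subset P$ be the union of the $2$-faces dual
to $\cE$, and let $S$ be its preimage under the folding map $N\to P$. The preimage of each
$2$-face is a closed embedded totally geodesic surface. By Lemma~\ref{lem:edges}(1), at most
two of these surfaces pass through any point, and they meet transversely and orthogonally.

Abresch and Schroeder \cite{AS92} proved that the complement of such an orthogonal
arrangement of codimension two in a closed hyperbolic manifold carries a complete metric of
finite volume with $-1\leq K<0$. We apply this to $V=N\setminus S$. We have $\|V\|>0$ by
Theorem~\ref{thm:positive}, and $\|V\|<\infty$ by Gromov's main inequality.

Remove from $P$ a thin open regular neighbourhood of $R$, compatible with the faces, and let
$F$ be its frontier in $P$. The preimage of what remains is a compact manifold $\overline V$
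whose interior is homeomorphic to $V$, and $\partial\overline V$ is the preimage of $F$.

\begin{lemma}\label{lem:surjective}
The boundary $\partial\overline V$ is connected, and
$\pi_1(\partial\overline V)\to\pi_1(\overline V)$ is surjective.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:edges}(2), $R$ is a connected subset of $\partial P$, so $F$ is connected.
By Lemma~\ref{lem:edges}(3), $R$ meets every facet, so $F$ meets the interior of every facet.
Join a point of $F$ in the interior of $P$ to the interior of each facet by a path in $F$.
The copies of these paths define a map to $\partial\overline V$ from the graph dual to the
tessellation of $N$. This graph is connected and meets every copy of $F$, so
$\partial\overline V$ is connected.

By general position, a loop in $V$ can be homotoped in $V$ off the $2$-skeleton of the
tessellation. Since the open cells and the open facets are contractible, it can then be
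homotoped into the image of our graph.
\end{proof}

Monod and Zhou proved that every epimorphism of groups induces an injection in real bounded
cohomology in all degrees \cite[Theorem~D]{MZ26}. By Lemma~\ref{lem:surjective} and Gromov's
Mapping Theorem \cite{Gro82}, the last map in the exact sequence
\[
 H^3_b(\partial\overline V)\xrightarrow{\ \delta\ }
 H^4_b(\overline V,\partial\overline V)\longrightarrow
 H^4_b(\overline V)\longrightarrow H^4_b(\partial\overline V)
\]
is injective. Hence $\delta$ is surjective. Since $\|V\|$ is finite, we have
$\|\partial\overline V\|=0$ \cite{Gro82,Loh08}. Thus, for every
$\beta\in H^3_b(\partial\overline V)$,
\[
 \langle\delta\beta,[\overline V,\partial\overline V]\rangle
 =\pm\langle\beta,[\partial\overline V]\rangle=0 .
\]
So every bounded relative class vanishes on the fundamental class. By duality
\cite[Section~7.5]{Fri17}, $\|\overline V,\partial\overline V\|=0$. \qed

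\end{document}
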